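\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title[Failure of self-similar asymptotics in 1-D]{One dimensional dissipative Boltzmann equation: uniqueness of the profile and failure of self-similar asymptotics for very hard potentials}
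\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the one dimensional dissipative Boltzmann equation with collision rate $|x-y|^\gamma$ and any fixed restitution coefficient in $[0,1)$. For all large $\gamma$ we prove that (1) there is exactly one self-similar profile, (2) this profile has unstable oscillatory modes, whose number tends to infinity with $\gamma$, and (3) for a residual set of initial data, of finite energy or in the Schwartz class, the rescaled solution has no weak limit. In this regime the uniqueness part of the Ernst--Brito conjecture is therefore true and its convergence part is false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large time behavior of solutions to
\begin{equation}\label{eq}
\partial_tf=\Q(f,f),\qquad f(0,x)=f_0(x),\qquad x\in\R,
\end{equation}
where
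\[
\Q(f,f)(x)=\int_\R f(x+ar)f(x-br)|r|^\gamma\dd r-f(x)\int_\R f(y)|x-y|^\gamma\dd y .
\]
Here $\gamma>0$, $a\in(0,1)$ and $b=1-a$. Particles with velocities $x,y$ collide at rate $|x-y|^\gamma$ and leave with velocities
\[
x'=bx+ay,\qquad y'=ax+by .
\]
Since $\Q$ is symmetric in $a$ and $b$, we fix $a\in(0,\frac12]$. The restitution coefficient is $\alpha=b-a\in[0,1)$, and $\alpha=0$ corresponds to sticky particles.

The Maxwell case $\gamma=0$, introduced in \cite{BK}, can be treated by Fourier methods. Its self-similar profile is explicit and attracts the solutions of finite energy \cite{BC,BCT,CT,FPTT}. For $\gamma>0$, Alonso, Bagland, Cheng and Lods \cite{ABCL} determined the cooling rate and constructed a self-similar profile. They left open whether it is unique and whether it attracts other solutions; their simulations for $\gamma=1,2,3$ support both properties and suggest that relaxation gets faster as $\gamma$ grows. We show that for large $\gamma$ the profile is unique but does not attract.

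The rest of this section states the problem and the results. Section \ref{s:cauchy} contains the Cauchy theory and first estimates on profiles. Section \ref{s:shape} describes the profiles as $\gamma\to\infty$, and Section \ref{s:uniq} proves uniqueness. Unstable eigenvalues are constructed in Section \ref{s:eig}, and non-convergence is deduced in Section \ref{s:non}. Section \ref{s:end} lists what remains open.

\subsection{Self-similar variables and the Ernst--Brito conjecture}
Equation \eqref{eq} conserves mass and momentum, which we normalize to $1$ and $0$, and it dissipates energy. Put
\[
f(t,x)=e^sg(s,e^sx),\qquad e^s=(1+\gamma t)^{1/\gamma}.
\]
Then $g(0)=f_0$ and
\begin{equation}\label{gs}
\partial_sg+\partial_x(xg)=\Q(g,g).
\end{equation}
Self-similar solutions of \eqref{eq} correspond to solutions of
\begin{equation}\label{steady}
(xG)'=\Q(G,G).
\end{equation}
The conjecture of Ernst and Brito \cite{EB}, in the form given to it for this model in \cite{ABCL,ABCLT}, is that both of the following questions have a positive answer.
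\begin{enumerate}[\bf Question 1.]
\item Is the self-similar profile $G$ unique?
\item Does $g(s)$ converge to $G$ as $s\to\infty$?
\end{enumerate}

The known results for hard potentials are perturbative. Mischler and Mouhot \cite{MM} answered both questions positively for nearly elastic hard spheres in higher dimension. In dimension one, Alonso, Bagland, Ca\~nizo, Lods and Throm \cite{ABCLT} proved uniqueness for small $\gamma$ by perturbing the Maxwell model; their proof is written for $a=\frac12$. The nearly elastic regime is studied formally and numerically in \cite{BTE}. Oscillations that compete with self-similarity have been found for coagulation equations \cite{HNV,LNV}, but we know of no earlier counterexample for \eqref{eq}.

\subsection{Notations}
We write $\langle x\rangle=(1+x^2)^{1/2}$, $x_\pm=\max(\pm x,0)$ and $\|f\|_k=\int\langle x\rangle^k|f|\dd x$, the norm of $L^1_k$. Let
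\[
\D=\Big\{f\in L^1_2:\ f\ge0,\ \int f=1,\ \int xf=0\Big\},\qquad
T=\begin{cases}\log(1/\alpha)&\text{if }\alpha>0,\\ \log\gamma&\text{if }\alpha=0.\end{cases}
\]
The Schwartz space is denoted by $\mathcal S$. Weak convergence of measures is tested against bounded continuous functions. The relation $A\asymp B$ means $cB\le A\le CB$. In Sections \ref{s:shape}--\ref{s:eig} we let $\gamma\to\infty$, and the constants $c,C>0$ and the terms $o(1)$ do not depend on $\gamma$ or on the profile considered. In Section \ref{s:non}, $\gamma$ is fixed.

\subsection{Collision operator and definition of profiles}
With $\Delta\varphi(x,y)=\varphi(x')+\varphi(y')-\varphi(x)-\varphi(y)$, the symmetric bilinear form of $\Q$ is
\[
\int\Q(f,g)\varphi=\frac12\iint|x-y|^\gamma\Delta\varphi(x,y)f(x)g(y)\dd x\dd y .
\]
Thus $\Q(f,g)=\Q^+(f,g)-\frac12(f\nu_g+g\nu_f)$, where $\nu_f=\nu_f^++\nu_f^-$ and
\begin{gather*}
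\Q^+(f,g)(z)=\frac12\int|r|^\gamma\big[f(z+ar)g(z-br)+g(z+ar)f(z-br)\big]\dd r,\\
\nu_f^\pm(x)=\int(x-y)_\pm^\gamma f(y)\dd y .
\end{gather*}

\begin{defi}
A \emph{profile} is a function $G\in\D\cap L^1_{2+\gamma}$ that solves \eqref{steady} in the sense of distributions. The linearized operator at $G$ is $\LL h=-(xh)'+2\Q(h,G)$.
\end{defi}

The moment of order $2+\gamma$ is the one that appears in the energy balance. We use two results of \cite{ABCL}, valid for every $\gamma>0$.
\begin{enumerate}[(A)]
\item There is a profile with finite moments of all orders.
\item A centered probability measure other than $\delta_0$ that solves \eqref{steady} and has a finite moment of order $\max(\gamma,2)$ is absolutely continuous.
\end{enumerate}

\subsection{Strategy and main results}
The first theorem answers Question 1 for large $\gamma$.

\begin{theo}\label{t:uniq}
For every $a\in(0,\frac12]$ and all sufficiently large $\gamma$ there is exactly one profile $G$. It is even, positive and of class $C^1$, and
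\[
\lim_{\gamma\to\infty}\Big\|G-\frac{\one_{\{e^{-T}<2|x|<1\}}}{2T|x|}\Big\|_{L^1}=0 .
\]
\end{theo}

The other two answer Question 2.

\begin{theo}\label{t:eig}
Let $a\in(0,\frac12]$ and $k\in\mathbb Z\setminus\{0\}$. For all sufficiently large $\gamma$, the operator $\LL$ has an eigenvalue
\[
\mu_k=1+\frac{2\pi ik+o(1)}{T}\qquad(\gamma\to\infty).
\]
Its eigenfunction is odd, has finite moments of all orders, and has zero mass and zero momentum.
\end{theo}

\begin{theo}\label{t:non}
For every $a\in(0,\frac12]$ there is $\gamma_0(a)$ such that the following holds for each $\gamma\ge\gamma_0(a)$. There are $\delta>0$ and a residual set of initial data $f_0\in\D$ for which
\begin{enumerate}
\item $\limsup_{s\to\infty}\|g(s)-G\|_2\ge\delta$;
\item $g(s)$ has no weak limit as $s\to\infty$;
\item for some integer $k\ge2$, the quantity $t^{k/\gamma}\int x^kf(t,x)\dd x$ has no limit as $t\to\infty$.
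\end{enumerate}
The same is true in $\D\cap\mathcal S$ with the topology of $\mathcal S$.
\end{theo}

Both spaces are complete metric spaces, so non-convergent data are dense in them, also arbitrarily close to $G$. The threshold $\gamma_0(a)$ comes from compactness arguments and is not explicit. In particular, nothing is claimed for hard rods, $\gamma=1$.

Here is the heuristic picture behind the proofs. For large $\gamma$, almost all collisions occur between the two edges of the distribution. The drift in \eqref{gs} carries a particle to an edge, near $\pm\frac12$. There it collides and is sent back to $\pm\frac\alpha2$, or to within $1/\gamma$ of the origin if $\alpha=0$. One such round takes the time $T$. A collision preserves the mean velocity of the pair. A displacement of the midpoint of the two edges is therefore stored in the outgoing pair, and it returns one round later multiplied by $e^T$. This gives the relation $e^{\mu T}=e^T$. The root $\mu=1$ is the translation mode, which is removed by fixing the momentum. No conservation law removes the other roots.

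Uniqueness is more delicate. When $\alpha>0$, the limit picture has a one-parameter family of steady states with unequal edges. The selection is made by the two fluxes across the origin, which are exponentially small and must cancel. We estimate them up to constant factors, and then show that a shift of the edges changes them in opposite directions.

Several tools are classical: the weighted $L^1$ estimate and the Povzner-type bound of Section \ref{s:cauchy} (see \cite{MW,ABCL}), the Birman--Schwinger reduction of Section \ref{s:eig}, and the invariant cones of Section \ref{s:non}.

\section{Cauchy theory and a priori estimates}\label{s:cauchy}

Fix $p_0\ge2$ with $2(1-a/2)^{p_0}\le\frac13$. We assume $\gamma\ge p_0$ from now on.

\subsection{Solutions of finite energy}
Let $\X=C([0,\tau];L^1_2)\cap L^1(0,\tau;L^1_{2+\gamma})$, where $\tau>0$ is arbitrary. From the weak form,
\begin{equation}\label{bil}
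\|\Q(f,g)\|_2\le C\big(\|f\|_{2+\gamma}\|g\|_0+\|f\|_0\|g\|_{2+\gamma}\big).
\end{equation}

\begin{lem}\label{l:lin}
Let $m\in\X$ take values in probability densities, and let $h_0\in L^1_2$ and $S\in L^1(0,\tau;L^1_2)$. The problem $\partial_th=2\Q(h,m)+S$, $h(0)=h_0$, has a unique solution in $\X$, and
\[
\|h\|_\X\le C\Big(\|h_0\|_2+\int_0^\tau\|S\|_2\dd t\Big),
\]
where $C$ depends only on $a,\gamma,\tau$ and a bound for $\|m\|_\X$.
\end{lem}

\begin{proof}
Let $\varpi=1+\eta x^2$ with $\eta>0$. Keeping the sign of the term $-h\nu_m$ and bounding the other terms by their absolute values, we get
\begin{equation}\label{sign}
\begin{split}
2\int\Q(h,m)\sgn(h)\varpi&\le\iint|x-y|^\gamma\big[2\varpi(y)-2ab\eta(x-y)^2\big]|h(x)|m(y)\dd x\dd y\\
&\le\int|h|\big(C\|m\|_{2+\gamma}-c\langle x\rangle^{2+\gamma}\big).
\end{split}
\end{equation}
Gronwall's lemma gives the estimate and uniqueness. If $m,h_0,S$ are supported in $[-M,M]$, the problem is a linear differential equation in $L^1(-M,M)$. The general case follows by approximation, using the estimate and \eqref{bil}.
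\end{proof}

\begin{lem}\label{l:povz}
If $p\ge p_0$ and $f\in\D\cap L^1_{p+\gamma}$, then $\nu_f^\pm(x)\ge x_\pm^\gamma$ and
\[
\int\Q(f,f)x_\pm^p\le-\frac12\int x_\pm^p\,\nu_f^\pm f .
\]
\end{lem}

\begin{proof}
The first bound is Jensen's inequality. Let $\varphi=x_+^p$. By convexity $\Delta\varphi\le0$. If $x>0$ and $y\le x/2$, then $y'\le x'\le(1-a/2)x$, so $\Delta\varphi\le-\frac23x^p$. Finally $\int_{y\le x/2}(x-y)^\gamma f(y)\dd y\ge\nu_f^+(x)-(x/2)^\gamma\ge\frac34\nu_f^+(x)$. The other sign follows by reflection.
\end{proof}

\begin{prop}\label{p:cauchy}
For $f_0\in\D$, equation \eqref{eq} has a unique solution $f\in\X$ with values in $\D$. The map $f_0\mapsto f$ is Lipschitz on bounded subsets of $\D$, and
\begin{equation}\label{mom}
\int x_\pm^pf(t,x)\dd x\le\Big(\frac{2p}{\gamma t}\Big)^{p/\gamma},\qquad p\ge p_0,\ t>0 .
\end{equation}
\end{prop}

\begin{proof}
For data supported in $[-M,M]$, \eqref{eq} is a quadratic differential equation in $L^1(-M,M)$. It preserves positivity, mass and momentum, so its solution is global. By Jensen's inequality,
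\[
\frac{\mathrm d}{\mathrm dt}\int x^2f=-ab\iint|x-y|^{2+\gamma}f(x)f(y)\dd x\dd y\le-ab\int|x|^{2+\gamma}f,
\]
which bounds $\|f\|_\X$ in terms of $\|f_0\|_2$. Lemma \ref{l:povz} shows that $m_p=\int x_\pm^pf$ satisfies $m_p'\le-\frac12m_p^{1+\gamma/p}$, which gives \eqref{mom}. The difference of two solutions solves the problem of Lemma \ref{l:lin}, with $m$ their average and $S=0$. This gives uniqueness and the Lipschitz bound. General data are treated by density.
\end{proof}

We write $g(s)=\Phi_sf_0$ for the corresponding solution of \eqref{gs}. By \eqref{mom}, all its moments are bounded for $s\ge1$.

\subsection{First estimates on profiles}
Let $G$ be a profile, $\nu=\nu_G$ and $\nu^\pm=\nu_G^\pm$. Applying \eqref{mom} to the self-similar solution and letting $t\to\infty$, we get
\begin{equation}\label{momG}
\int x_\pm^pG\le(2p)^{p/\gamma},\qquad p\ge p_0 .
\end{equation}
Let $J=\iint(x-y)_+^\gamma G(x)G(y)\dd x\dd y$ be the total collision rate. Let $(X,Y)$ be a random pair with density $J^{-1}(x-y)_+^\gamma G(x)G(y)$, so that $X$ has density $\nu^+G/J$ and $Y$ has density $\nu^-G/J$. The outgoing velocities satisfy $Y<Y'\le X'<X$. Integrating \eqref{steady} over $(z,\infty)$ gives
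\begin{equation}\label{flux}
zG(z)=j_+(z)-j_-(z),\qquad j_+(z)=J\,\PP(X'<z<X),\quad j_-(z)=J\,\PP(Y<z<Y').
\end{equation}
In particular $|z|G(z)\le J$, and $zG(z)\le J\,\PP(X>z)$.

For $\Re\mu\ge0$ and $q\in L^1$, the equation $\mu h+(xh)'+\nu h=q$ has exactly one integrable solution,
\begin{equation}\label{res}
\RR_\mu q(x)=\int_0^1t^\mu q(tx)\exp\Big(-\int_t^1\nu(\tau x)\frac{\mathrm d\tau}\tau\Big)\dd t .
\end{equation}
Indeed, the nonzero homogeneous solutions are not integrable at $0$. Hence $G=\RR_0\Q^+(G,G)$, and
\begin{equation}\label{supG}
G(x)\le\sup_{|z|\le|x|}\Q^+(G,G)(z).
\end{equation}
The reflection $G(-x)$ is also a profile, so each estimate below has a mirror image, which we use without comment.

\begin{lem}\label{l:first}
For $p\ge p_0$ there is a unique $R_p>0$ with $\nu^+(R_p)=4p$, and
\begin{equation}\label{tail}
R_p\le(4p)^{1/\gamma},\qquad\int x_+^pG\le2R_p^p,\qquad\PP(X>z)\le4(R_p/z)^p\quad(z>0).
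\end{equation}
Moreover $G\le Je^{C\gamma}$ on $[-2,2]$, with $C$ depending only on $a$. The function $G$ is positive and $C^1$, both $G$ and $G'$ decay faster than any exponential, and $\LL G'=G'$.
\end{lem}

\begin{proof}
Testing \eqref{steady} with $x_+^p$ and using Lemma \ref{l:povz}, we find
\[
J\,\mathbb EX_+^p=\int x_+^p\nu^+G\le2p\int x_+^pG .
\]
Since $\nu^+$ is increasing on $[0,\infty)$, this gives $\nu^+(0)\le2p$, so $R_p$ is well defined. It also gives $\int_{R_p}^\infty x^pG\le\frac12\int x_+^pG$. Hence $\int x_+^pG\le2\int_0^{R_p}x^pG\le2R_p^p\min(1,J/p)$. Together with $\nu^+(x)\ge x_+^\gamma$, this proves \eqref{tail}. The choice $4p=z^\gamma/e$ yields
\begin{equation}\label{far}
zG(z)\le4J\exp\big(-z^\gamma/(4e\gamma)\big)\qquad\text{if }z>0,\ z^\gamma\ge4ep_0 .
\end{equation}

One of $z+ar$ and $z-br$ has modulus at least $|r|/2$, and there $G\le2J/|r|$. Therefore
\[
\Q^+(G,G)(z)\le4Ja^{-\gamma}\int|x-z|^{\gamma-1}G(x)\dd x .
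\]
By \eqref{momG} and \eqref{supG}, $G$ is locally bounded and $G\le Je^{C\gamma}$ on $[-2,2]$.

With \eqref{far}, it follows that $\Q^+(G,G)$ is continuous and decays faster than any exponential. Thus $G$ is continuous and $xG\in C^1$. In the integral defining $\Q^+(G,G)$, write $|r|^\gamma=|r|^{\gamma-1}\sgn(r)\,[(z+ar)-(z-br)]$. Each of the two resulting terms has a factor $xG$, on which a derivative can be placed. So $\Q^+(G,G)\in C^1$, and $G\in C^1$ by \eqref{res}. The decay of $G'$ follows from \eqref{steady}, and differentiating \eqref{steady} gives $\LL G'=G'$.

Finally, $xG(x)\exp(\int_1^x\nu(t)\dd t/t)$ is nondecreasing for $x>0$, and $G$ has mass on both half-lines. So $G>0$ for large $|x|$. Then $\Q^+(G,G)>0$ everywhere, and $G>0$ by \eqref{res}.
\end{proof}

\section{Shape of the profiles for large $\gamma$}\label{s:shape}

\subsection{The two edges}
Define $R,L>0$ by $\nu^+(R)=\nu^-(-L)=8\gamma$, so that $R=R_{2\gamma}$. Put $d=R+L$ and
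\[
U_K(x)=\frac J{|x|+1/\gamma}\exp\big(-K\gamma\operatorname{dist}(x,[-L,R])\big).
\]

\begin{lem}\label{l:edge}
As $\gamma\to\infty$, the following hold.
\begin{enumerate}[(i)]
\item $(X-R,Y+L)\to0$ in probability, $d\to1$, and $\min(R,L)\ge a-o(1)$.
\item $c/\gamma\le J\le C$ and $Jd^\gamma\asymp\gamma^2$.
\item $\nu(x)\le C_A\gamma e^{-c\gamma(R-x)}$ for $0\le x\le R+A/\gamma$, and $\nu(x)\ge c\gamma(1+c(x-R))^\gamma$ for $x\ge R$.
\item $G\le C_KU_K$ for every $K\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: lower bound for $J$.} By \eqref{momG} with $p=\gamma$, the interval $[-2,2]$ carries mass at least $\frac12$. On it $G\le J\min(e^{C\gamma},1/|x|)$. Hence $J\ge c/\gamma$.

\emph{Step 2: proof of (i).} By \eqref{tail}, $X\le R+o(1)$ and $Y\ge-L-o(1)$ in probability, and $R,L\le1+o(1)$. Along a subsequence, $R\to R_*$, $L\to L_*$, and $(X,Y)\to(X_*,Y_*)$ in law. Since $\PP(X-Y<1-\delta)\le(1-\delta)^\gamma/J$, we have $X_*-Y_*\ge1$.

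By Minkowski's inequality, $N=(\nu^-)^{1/\gamma}$ is convex and $1$-Lipschitz. It is nonincreasing and $N(-L)\to1$. Let $y_0\ge-L_*$ be in the support of the law of $Y_*$, and let $I=(y_0-\delta,y_0+\delta)$. Then $N\le1+3\delta$ on $I$ for large $\gamma$, so
\[
8\gamma=\nu^+(R)\ge(R-y_0-\delta)_+^\gamma\int_IG\ge(R-y_0-\delta)_+^\gamma(1+3\delta)^{-\gamma}J\,\PP(Y\in I).
\]
Taking $\gamma$-th roots and letting $\delta\to0$ gives $R_*-y_0\le1$. Thus $Y_*\ge R_*-1$. Since $X_*\le R_*$ and $X_*-Y_*\ge1$, we get $X_*=R_*$ and $Y_*=R_*-1$. By symmetry $Y_*=-L_*$, so $d\to1$. Now \eqref{flux} gives
\begin{equation}\label{limflux}
zG(z)/J\to\one_{(R_*-a,R_*)}(z)-\one_{(-L_*,a-L_*)}(z),
\end{equation}
locally uniformly away from the endpoints. The two intervals are disjoint and the left side has the sign of $z$. Hence $R_*,L_*\ge a$. Since $\int G=1$, \eqref{limflux} also gives $J\le C$.

\emph{Step 3: proof of (iii).} By \eqref{tail} and H\"older's inequality, $N(0)\le2^{1/(2\gamma)}R\le1-a+o(1)$. Convexity gives
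\[
N(y)\le N(-L)(1-c(y+L))\ \text{ on }[-L,0],\qquad N(y)\ge N(-L)(1+c|y+L|)\ \text{ for }y\le-L .
\]
These bounds, their mirror images and the Lipschitz property prove (iii). They also show that $R_{2K\gamma}\le R+C_K/\gamma$.

\emph{Step 4: proof of (ii).} We have $G(y)\le J|y|^{-1}\min(1,4(L/|y|)^{2\gamma})$ for $y<0$. Therefore
\[
8\gamma=\nu^+(R)\le(R+L/2)^\gamma+CJd^\gamma/\gamma ,
\]
and $Jd^\gamma\ge c\gamma^2$. For the converse, the density of $Y$ is at most $\nu^-(y)/|y|$. By (i), (iii) and \eqref{tail}, there is $A$ with $\PP(|Y+L|\le A/\gamma)\ge\frac12$. On this interval $\nu^-\le C\gamma$, so its mass under $G$ is at least $cJ/\gamma$. Hence $8\gamma=\nu^+(R)\ge cJd^\gamma/\gamma$.

\emph{Step 5: proof of (iv).} For $R\le z\le2$, \eqref{tail} with $p=2K\gamma$ gives $zG(z)\le C_KJe^{-K\gamma(z-R)}$. For $z\ge2$ the same follows from \eqref{far}. It remains to prove $\|G\|_\infty\le CJ\gamma$. From $t\le e^{t-1}$,
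\begin{equation}\label{prod}
(x-y)_+^\gamma\le d^\gamma e^{\gamma(x-R)/d}e^{-\gamma(y+L)/d}.
\end{equation}
With \eqref{supG} and the bounds already obtained, this yields
\[
\|G\|_\infty\le Cd^\gamma\|e^{\gamma(x-R)/d}G\|_\infty\|e^{-\gamma(y+L)/d}G\|_{L^1}\le Cd^\gamma\big(J+e^{-c\gamma}\|G\|_\infty\big)\frac J\gamma .
\]
Since $Jd^\gamma\le C\gamma^2$, the last term is absorbed.
\end{proof}

We record three consequences. By (iii), for all $A,K$,
\begin{equation}\label{surv}
\int_{1/\gamma}^{R+A/\gamma}\nu(t)\frac{\mathrm dt}t\le C_A,\qquad\exp\Big(-\int_z^x\nu(t)\frac{\mathrm dt}t\Big)\le C_Ke^{-K\gamma(x-z)}\quad(R\le z\le x).
\end{equation}
By \eqref{prod}, for $K\ge3$,
\begin{equation}\label{joint}
(x-y)_+^\gamma U_K(x)U_K(y)\le CJ\gamma^2e^{-\gamma(|x-R|+|y+L|)/4}.
\end{equation}

\subsection{The fluxes across the origin}
A pair at the edges has $x'=z_1:=bd-L$. To get below $z_1$, a particle must collide again with the left edge before it reaches the right one. Each such collision multiplies its distance to $-L$ by $b$. This suggests the weight
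\[
E_+(z)=\prod_{k\ge1}\min\Big\{1,\frac{z+L}{b^kd}\Big\}^\gamma,\qquad z\ge-L/2 .
\]
We define $E_-$ by exchanging $L$ and $R$. The number of factors different from $1$ is bounded. Hence $E_+\ge e^{-C\gamma}$, and $\log E_+$ is nondecreasing with Lipschitz constant at most $K_0\gamma$, where $K_0=K_0(a)$. Also $E_+=1$ on $[z_1,\infty)$.

Put $r_*=a^2/4$ and $x_*=x_*(z)=(z+L)/b-L$. For $-A/\gamma\le z\le z_1+A/\gamma$ we have
\begin{equation}\label{func}
x_*\ge z+2r_*,\qquad(x_*+L)^\gamma E_+(x_*)\asymp d^\gamma E_+(z),
\end{equation}
with equality in the second relation if $z\le z_1$. We now fix $K=K_0+4/a+1$.

\begin{lem}\label{l:star}
If $-A/\gamma\le z\le z_1+A/\gamma$ and $x'\le z<x$, then
\[
(x-y)^\gamma\frac{E_+(x)}{|x|+1/\gamma}U_K(y)\le C_A\gamma^2E_+(z)e^{-\gamma(|x-x_*|+|y+L|)/4}.
\]
\end{lem}

\begin{proof}
Let $\xi=x-x_*$, $\eta=y+L$ and $\lambda=1/(x_*+L)\in[\frac12,\frac2a]$. The condition $x'\le z$ reads $b\xi+a\eta\le0$, so $\xi_+\le\eta_-$. We have
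\[
(x-y)^\gamma\le(x_*+L)^\gamma e^{\gamma\lambda(\xi-\eta)},\qquad E_+(x)\le E_+(x_*)e^{K_0\gamma\xi_+}.
\]
By the choice of $K$, $\lambda(\xi-\eta)+K_0\xi_+-K\eta_-\le-\frac12(|\xi|+|\eta|)$. As $x_*$ and $L$ are bounded below, $(|x|+1/\gamma)^{-1}(|y|+1/\gamma)^{-1}\le Ce^{\gamma(|\xi|+|\eta|)/4}$. We conclude by \eqref{func} and $Jd^\gamma\le C\gamma^2$.
\end{proof}

\begin{lem}\label{l:inner}
We have $j_+\le CJE_+$ on $[0,\infty)$, $G\ge c_AJE_+$ on $[r_*,R+A/\gamma]$, and $j_+(0)\ge cJE_+(0)$. Consequently $R-L=O(1/\gamma)$.
\end{lem}

\begin{proof}
\emph{Upper bound.} For $\zeta\ge0$ let $M(\zeta)=\sup_{z\ge\zeta}j_+(z)/(JE_+(z))$. It is finite, and $M(\zeta)\le1$ if $\zeta\ge z_1$. By \eqref{flux}, $G(x)\le M(x)JE_+(x)/x$ for $x>0$.

Let $0\le z\le z_1$ and apply Lemma \ref{l:star} to $j_+(z)=\iint_{x'<z<x}(x-y)^\gamma G(x)G(y)$. The part $x\ge z+r_*$ is at most $CM(z+r_*)JE_+(z)$. On the part $x<z+r_*$ we gain a factor $e^{-c\gamma}$. There $G/(JE_+)\le\min(M(0)/x,e^{C\gamma})$, whose integral is at most $C\gamma(1+M(0))$. Hence
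\[
M(\zeta)\le1+CM(\zeta+r_*)+o(1)(1+M(0)).
\]
A bounded number of iterations gives $M(0)\le C+o(1)M(0)$.

\emph{Lower bounds.} By \eqref{limflux}, \eqref{surv} and the monotonicity of $xG\exp(\int\nu\dd t/t)$, we have $G\ge c_AJ$ on $[z_1+r_*/2,R+A/\gamma]$. The same holds near $-L$.

Suppose that $0\le z\le z_1$ and that $G\ge cJE_+$ on $[z+r_*,R]$. On the rectangle
\[
x_*-2/\gamma<x<x_*-1/\gamma,\qquad-L<y<-L+1/\gamma,
\]
we have $z-2/\gamma<x'<z<x$. So \eqref{func} gives
\begin{equation}\label{rect}
\PP(z-2/\gamma<X'<z<X)\ge cE_+(z).
\end{equation}
By \eqref{res} and \eqref{surv}, $G(x)\ge cJ\,\PP(1/\gamma<X'<x)$ for $1/\gamma\le x\le R$. If $z\ge3/\gamma$, we deduce that $G\ge cJE_+(z)$ on $[z,R]$. Starting from $z=z_1$ and descending in steps of length $r_*$, we obtain the lower bound on $G$. Then \eqref{rect} with $z=0$ gives the lower bound on $j_+(0)$. If $z_1<0$, the rectangle with $x_*=R$ gives $j_+(0)\ge cJ$ directly.

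\emph{Balance.} By \eqref{flux}, $j_+(0)=j_-(0)$. Hence $E_+(0)\asymp E_-(0)$. If $L\le R$, each factor of $E_-(0)$ is at least the corresponding factor of $E_+(0)$, and the ratio of the first factors is at least $(d/2L)^\gamma$. So $(d/2L)^\gamma\le C$. The case $R\le L$ is symmetric.
\end{proof}

Changing $R$ and $L$ by $O(1/\gamma)$ affects only the constants in the bounds above. So we may take $R=L$. Then $z_1=\alpha R$ and $E_+=E_-=:E$. Note that
\begin{equation}\label{Edec}
E(z)\le E(\tilde z)e^{-c\gamma(\tilde z-z)}\qquad(0\le z\le\tilde z\le\alpha R).
\end{equation}

\begin{prop}\label{p:shape}
We have $2JT\to1$, and the $L^1$ limit stated in Theorem \ref{t:uniq} holds. We may take
\[
d=2R=(\gamma^2T)^{1/\gamma},
\]
independently of the profile. With this choice, for every $K'\ge1$,
\begin{equation}\label{env}
G\le C_{K'}W_{K'},\qquad W_{K'}(x):=\frac{E(|x|)}{T(|x|+1/\gamma)}e^{-K'\gamma(|x|-R)_+}.
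\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{env} with $J$ in place of $1/T$. For $|x|\ge1/\gamma$ it follows from Lemmas \ref{l:edge} and \ref{l:inner}. For $|z|\le1/\gamma$, $\Q^+(G,G)(z)$ is the sum of the integrals of $(x-y)_+^\gamma G(x)G(y)$ along the lines $x'=z$ and $y'=z$. On the first line, the part $x>1/\gamma$ contributes at most $C\gamma JE(0)$, by Lemma \ref{l:star}. On the remaining part $x-y\le C/\gamma$, so its contribution is smaller than any $e^{-C\gamma}$. The second line is symmetric, and \eqref{supG} completes the bound.

Let $B_A=\{\alpha R+A/\gamma\le|z|\le R-A/\gamma\}$. By \eqref{flux} and \eqref{joint},
\begin{equation}\label{bulk}
\big||z|G(z)-J\big|\le CJe^{-cA}\quad\text{on }B_A .
\end{equation}
For fixed $A$ we have $\int_{B_A}\mathrm dz/|z|=2T(1+o(1))$. By \eqref{Edec} and the bound just proved, the mass of $G$ outside $B_A$ is $O(J/\gamma)$ if $\alpha>0$ and $O(J)$ if $\alpha=0$. In both cases it is $o(JT)$. Letting $\gamma\to\infty$ and then $A\to\infty$, we obtain $2JT\to1$ and the $L^1$ limit. Finally $d^\gamma\asymp\gamma^2T$, so the stated choice changes $R$ by $O(1/\gamma)$.
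\end{proof}

From now on $R$ has this value and $W=W_K$. We have $1\le d\to1$ and $\int_{\R\setminus B_A}W\to0$ for each $A$.

\section{Uniqueness of the profile}\label{s:uniq}

Suppose that there are two distinct profiles $G,\tilde G$ for each $\gamma$ in a sequence tending to infinity. Put
\[
\varepsilon=\sup\frac{|G-\tilde G|}W\le C,\qquad h=\frac{G-\tilde G}\varepsilon,
\]
so that $\sup|h|/W=1$. We shall prove that $h=o(W)$ uniformly, which is a contradiction. We pass to subsequences freely.

With $\nu=\nu_G$, we have
\begin{equation}\label{eqh}
(xh)'+\nu h=S:=\Q^+(h,G+\tilde G)-\nu_h\tilde G .
\end{equation}
Let $k(x,y)=(x-y)_+^\gamma[h(x)G(y)+\tilde G(x)h(y)]$. By \eqref{flux},
\begin{equation}\label{fluxh}
zh(z)=i_+(z)-i_-(z),\qquad i_+(z)=\iint_{x'<z<x}k,\quad i_-(z)=\iint_{y<z<y'}k .
\end{equation}
Since $|k|\le C(x-y)_+^\gamma W(x)W(y)$, both \eqref{joint} and Lemma \ref{l:star} apply to $k$.

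\subsection{The boundary layers}
The gain term is negligible near and beyond the edges:
\begin{equation}\label{gain}
\Q^+(W,W)(z)\le e^{-c\gamma}W(z)\qquad\text{for }|z|\ge R-a/2 .
\end{equation}
Indeed, one of $z+ar$ and $z-br$ has modulus at least $|z|+a|r|$, and there $W\le W(z)e^{-Ka\gamma(|r|-1/2)_+}$. At the other point $W\le C\gamma$. Since $Ka\ge3$, we have $\int_0^\infty r^\gamma e^{-Ka\gamma(r-1/2)_+}\dd r\le2^{-\gamma}$, and \eqref{gain} follows.

The functions of $u$ obtained by evaluating $TG$, $T\tilde G$ and $Th$ at $\pm(R+u/\gamma)$ are bounded by $Ce^{-Ku_+}$. By \eqref{steady}, \eqref{eqh} and \eqref{gain}, they are locally Lipschitz, uniformly in $\gamma$. So they converge locally uniformly to limits $\Gamma_\pm$, $\tilde\Gamma_\pm$ and $H_\pm$.

\begin{lem}\label{l:layer}
After exchanging $G$ and $\tilde G$ if necessary, either $H_+=H_-=0$, or $H_->0>H_+$ everywhere. In the second case, for every $\zeta\in\R$,
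\[
\iint_{bu-av<\zeta}\mathsf k(u,v)\dd u\dd v>0,\qquad\mathsf k(u,v):=e^{u+v}\big[H_+(u)\Gamma_-(v)+\tilde\Gamma_+(u)H_-(v)\big].
\]
\end{lem}

\begin{proof}
We have $(d+(u+v)/\gamma)^\gamma/(\gamma^2T)\to e^{u+v}$. By \eqref{prod} and dominated convergence,
\[
\gamma^{-1}\nu(\pm(R+u/\gamma))\to\tfrac12\theta_\pm e^u,\qquad\theta_\pm:=2\int e^v\Gamma_\mp(v)\dd v .
\]
Since $R\to\frac12$, the limit of \eqref{steady} is $\Gamma_\pm'=-\theta_\pm e^u\Gamma_\pm$. By \eqref{bulk}, $\Gamma_\pm(-\infty)=1$. Hence
\[
\Gamma_\pm(u)=\exp(-\theta_\pm e^u),\qquad\theta_+\theta_-=2,
\]
and likewise for $\tilde\Gamma_\pm$. In the same way, with $n_\pm=\int e^uH_\pm$,
\[
H_\pm'+\theta_\pm e^uH_\pm=-2n_\mp e^u\tilde\Gamma_\pm .
\]
Let $I=\iint k=O(1/T)$. By \eqref{joint} and \eqref{fluxh}, $\big||z|h(z)-I\big|\le Ce^{-cA}/T$ on $B_A$. Therefore $0=\int h=2TI+O(e^{-cA})+o(1)$ for every $A$. This gives
\begin{equation}\label{TI}
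TI\to0,\qquad H_\pm(-\infty)=0 .
\end{equation}
Solving the differential equation,
\[
H_\pm(u)=-2n_\mp\int_0^{e^u}\exp\big(-\theta_\pm(e^u-\tau)-\tilde\theta_\pm\tau\big)\dd\tau .
\]
So $H_\pm$ has everywhere the sign of $-n_\mp$, and the alternative follows.

Assume $H_->0>H_+$, and let $F(u,v)=e^{u+v}\Gamma_+(u)\Gamma_-(v)$. If $\varepsilon\to\varepsilon_0>0$, then $\varepsilon_0H_\pm=\Gamma_\pm-\tilde\Gamma_\pm$. Thus $\theta_\pm=e^{\pm\sigma}\tilde\theta_\pm$ with $\sigma>0$, and $\varepsilon_0\mathsf k=F(u,v)-F(u-\sigma,v+\sigma)$. Since $a+b=1$, the integral of $\varepsilon_0\mathsf k$ over the half-plane is the integral of $F$ over the strip $\zeta-\sigma<bu-av<\zeta$, which is positive.

If $\varepsilon\to0$, then $\tilde\Gamma_\pm=\Gamma_\pm$ and $H_\pm=\theta_\mp n_\mp\Gamma_\pm'$. This gives $\theta_+n_+=-\theta_-n_-$, so $\mathsf k=\theta_-n_-(\partial_u-\partial_v)F$ with $n_->0$. The divergence theorem concludes.
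\end{proof}

\subsection{Propagation of the sign to the origin}

\begin{lem}\label{l:prop}
Assume $H_-\ge0\ge H_+$. Let $z=z_\gamma\ge0$ satisfy $\gamma(R-z)\to\infty$. Then
\begin{equation}\label{ipos}
\liminf Ti_+(z)/E(z)\ge0,
\end{equation}
and the inequality is strict if $H_\pm\ne0$ and $z\le\alpha R$. If also $\gamma z\to\infty$, then $\liminf h(z)/W(z)\ge0$.
\end{lem}

\begin{proof}
We first check that $i_-(z)=o(E(z)/T)$ when $\gamma z\to\infty$. By \eqref{fluxh}, the last assertion then follows from \eqref{ipos} at the same point.

If $\alpha=0$, then $E(z)=1$ and \eqref{joint} gives $|i_-(z)|\le Ce^{-c\gamma z}/T$. Let $\alpha>0$. The part $y<0$ of the domain of $i_-(z)$ lies in $\{y<0<y'\}$. By the mirror image of Lemma \ref{l:star}, it contributes at most $CE(0)/T$, which is $o(E(z)/T)$ by \eqref{Edec}. On the part $0\le y<z$ we use $W(y)\le\gamma E(z)/T$ and $\int x_+^\gamma W\le e^{-c\gamma}$.

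We prove \eqref{ipos} for all sequences with $z\ge\alpha R-nr_*$, by induction on $n\ge0$. A bounded number of steps suffices. There are three cases.

If $\gamma(z-\alpha R)\to+\infty$, then $E(z)=1$ and $Ti_+(z)=TI+o(1)\to0$, by \eqref{joint} and \eqref{TI}.

If $\gamma(z-\alpha R)\to\zeta\in\R$, put $x=R+u/\gamma$ and $y=-R-v/\gamma$, so that $x'=\alpha R+(bu-av)/\gamma$. By dominated convergence, $Ti_+(z)\to\iint_{bu-av<\zeta}\mathsf k$. Since $E(z)\asymp1$, Lemma \ref{l:layer} concludes.

If $\gamma(z-\alpha R)\to-\infty$, which requires $n\ge1$, put $x=x_*+u/\gamma$ and $y=-R-v/\gamma$. Then
\[
\frac{Ti_+(z)}{E(z)}=\iint_{bu<av,\ x>z}\frac{T(x-y)^\gamma}{\gamma^2E(z)}\big[h(x)G(y)+\tilde G(x)h(y)\big]\dd u\dd v .
\]
By Lemma \ref{l:star}, each of the two terms is bounded by $Ce^{-(|u|+|v|)/4}$. For fixed $(u,v)$ we have $x\ge z+r_*$ and $\gamma(R-x)\to\infty$. The induction hypothesis gives $h(x)\ge-o(W(x))$, so the first term has a nonnegative lower limit. The second term is $Th(y)$ multiplied by $(x-y)^\gamma\tilde G(x)/(\gamma^2E(z))$. By Lemma \ref{l:inner} and \eqref{func}, this factor lies between two positive constants depending on $(u,v)$. Moreover $Th(y)\to H_-(v)$. Fatou's lemma gives \eqref{ipos}, with strict inequality if $H_->0$.
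\end{proof}

\subsection{Proof of Theorem \ref{t:uniq}}
Suppose $H_->0>H_+$. Lemma \ref{l:prop} gives $i_+(0)>0$ for large $\gamma$. Applied to the pair $(\tilde G(-x),G(-x))$, it gives $i_-(0)<0$. This contradicts \eqref{fluxh} at $z=0$. Hence $H_\pm=0$.

Lemma \ref{l:prop} now applies to $\pm h(x)$ and to $\pm h(-x)$. So $h(z)=o(W(z))$ whenever $\gamma|z|\to\infty$ and $\gamma(R-|z|)\to\infty$. The same is true when $\gamma(R-|z|)$ stays bounded, because $H_\pm=0$. Two regions remain.

Let $|z|\le A/\gamma$, so that $W(z)\asymp\gamma E(0)/T$. By \eqref{eqh} and \eqref{res}, $|h(z)|\le\sup_{|t|\le|z|}|S(t)|$. For such $t$ we have $|\nu_h(t)|\le e^{-c\gamma}$, by \eqref{prod}. The gain term in $S(t)$ is the sum of the integrals of $k$ along the lines $x'=t$ and $y'=t$. On the first line $k$ is dominated as in Lemma \ref{l:star}. At distance $O(1/\gamma)$ from $(x_*,-R)$ we already know that $h(x)=o(W(x))$ and $h(y)=o(W(y))$. So this integral is $o(\gamma E(0)/T)$. The second line is symmetric, and $h(z)=o(W(z))$.

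Let $z\ge R$. By \eqref{prod} and $H_\pm=0$, we have $|\nu_h(z)|\le o(\gamma)e^{\gamma(z-R)}$ uniformly. With \eqref{gain} and \eqref{env} for $K'=K+1$, this gives $|S|\le o(\gamma)W$ on $[R,\infty)$. Integrating \eqref{eqh} from $R$ and using \eqref{surv},
\[
z|h(z)|\le C|h(R)|e^{-(K+1)\gamma(z-R)}+o(\gamma)\int_R^zW(t)e^{-(K+1)\gamma(z-t)}\dd t=o(1)\,zW(z).
\]
The region $z\le-R$ is symmetric.

Thus $h=o(W)$ uniformly, a contradiction. This proves uniqueness, and hence evenness. Existence is (A). The other assertions are in Lemma \ref{l:first} and Proposition \ref{p:shape}.\qed

\section{Unstable eigenvalues}\label{s:eig}

Let $G$ be the unique profile. Write
\[
\LL h=-(xh)'-\nu h+\B h,\qquad\B h=2\Q^+(h,G)-\nu_hG .
\]
Then $\mu$ is an eigenvalue of $\LL$ as soon as $1$ is an eigenvalue of $\mathcal K_\mu=\RR_\mu\B$. Fix $k\in\mathbb Z\setminus\{0\}$. We take $\mu=1+\zeta/T$, where either $\zeta=0$ or $|\zeta-2\pi ik|\le\min(1,T/2)$. Thus $\mu$ is bounded and $\frac12\le\Re\mu\le\frac32$. All estimates are uniform in $\zeta$.

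In this section $u=\gamma(|x|-R)$ and $v=\gamma(|y|-R)$. Let $\mathcal Y$ be the space of odd complex functions with finite norm
\[
\|h\|_w=\int_0^\infty|h|w\dd x,\qquad w(x)=\begin{cases}e^{u/2}&\text{if }u\le0,\\ e^{Ku}&\text{if }u\ge0.\end{cases}
\]
We put $\ell(h)=\int_0^\infty e^uh\dd x$ and $\phi_\mu(x)=\sgn(x)|x|^\mu$.

\subsection{Reduction to one dimension}
The next lemma shows that only collisions between the two edges matter. Let $\mathcal O_A=\{x>0>y,\ |u|+|v|<A\}$ and
\[
\Lambda(x,y)=(1+|u|+|v|+\gamma\one_{y>0})^2+e^{Kv}+e^{K\gamma(\max(|x'|,|y'|)-R)} .
\]

\begin{lem}\label{l:loc}
For $x>0$ and $A\ge0$,
\[
\int_{(x,y)\notin\mathcal O_A}\Big[|x-y|^\gamma\Lambda+d^\gamma e^{u+v}(1+e^{Kv})\one_{y<0}\Big]G(y)\dd y\le C\big(e^{-A/8}+e^{-c\gamma}\big)\gamma w(x).
\]
\end{lem}

\begin{proof}
Note that $w(x)\ge e^{-\gamma/3}e^{Ku_+}$. We have $\max(|x'|,|y'|)\le\max(|x|,|y|)-a|x-y|$, and $r^\gamma e^{-Ka\gamma r}\le e^{-\gamma}$ for $r\ge0$. So the last term of $\Lambda$ contributes at most $e^{-\gamma}(e^{Ku}+C)\le Ce^{-c\gamma}w(x)$.

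If $y>0$, then $|x-y|\le R+\max(u,v)/\gamma$, so $|x-y|^\gamma\le d^\gamma e^{-\gamma/2}e^{u_++v_+}$. By \eqref{env}, this region contributes at most $Ce^{-c\gamma}w(x)$.

If $y<0$, then $|x-y|^\gamma\le d^\gamma e^{(u+v)/d}$ with $1\le d\le\frac43$. For $\frac34\le\beta\le1$ we have $e^{\beta u}(1+|u|)^2\le Ce^{-|u|/8}w(x)$ and, by \eqref{env},
\[
\int e^{\beta v+|v|/8}\big((1+|v|)^2+e^{Kv}\big)G(y)\dd y\le\frac C{\gamma T}.
\]
Since $d^\gamma=\gamma^2T$, the lemma follows.
\end{proof}

\begin{prop}\label{p:rank}
The operator $\mathcal K_\mu$ on $\mathcal Y$ has a simple eigenvalue $\kappa(\mu)=1+o(1)$. It has an eigenfunction $h_\mu$, holomorphic in $\mu$, with
\[
\|h_\mu-G'\|_w=o(1/T),\qquad\|G'\|_w\asymp|\ell(G')|\asymp1/T .
\]
\end{prop}

\begin{proof}
Let $\varrho_\mu(z)=\RR_\mu(\delta_z-\delta_{-z})\in\mathcal Y$. It is odd in $z$, and for $z,\xi>0$,
\[
\varrho_\mu(z)(\xi)=\one_{\xi>z}\,\frac1\xi\Big(\frac z\xi\Big)^\mu\exp\Big(-\int_z^\xi\nu(t)\frac{\mathrm dt}t\Big).
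\]
Since $G$ is even,
\begin{equation}\label{Kmu}
\mathcal K_\mu h=\int_0^\infty h(x)\int_\R|x-y|^\gamma G(y)\big[\varrho_\mu(x')+\varrho_\mu(y')-\varrho_\mu(y)\big]\dd y\dd x .
\end{equation}
By \eqref{surv},
\[
\|\varrho_\mu(z)\|_w\le C\gamma^{-1}\big(1+e^{K\gamma(|z|-R)}\big).
\]
So the bracket in \eqref{Kmu} has norm at most $C\Lambda/\gamma$. By Lemma \ref{l:loc}, $\mathcal K_\mu$ is uniformly bounded on $\mathcal Y$. It depends holomorphically on $\mu$.

Let $z_0=R-a/2$. On $[0,z_0]$, both $\nu$ and $w$ are at most $e^{-c\gamma}$. Hence, in $\mathcal Y$,
\[
\varrho_\mu(z)=\phi_\mu(z)z_0^{-\mu}\varrho_\mu(z_0)+O(e^{-c\gamma}),\qquad|z|\le z_0 .
\]
On $\mathcal O_A$ we have $|x'|,|y'|\le z_0$ and $x'+y'=x+y=O(1/\gamma)$. As $\phi_\mu$ is odd and locally H\"older continuous, we get there
\[
\|\varrho_\mu(x')+\varrho_\mu(y')\|_w=o(1/\gamma).
\]
On $\mathcal O_A$ we also have $\|\varrho_\mu(y)-\varrho_1(y)\|_w=o(1/\gamma)$, by the formula for $\varrho_\mu$ and \eqref{surv}, and $|x-y|^\gamma=d^\gamma e^{u+v}(1+o(1))$. Letting $\gamma\to\infty$ and then $A\to\infty$ in Lemma \ref{l:loc}, we obtain
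\[
\|\mathcal K_\mu-P\|\to0,\qquad Ph=\ell(h)\psi,\qquad\psi=-d^\gamma\int_{y<0}e^vG(y)\varrho_1(y)\dd y .
\]
The rank one operator $P$ does not depend on $\mu$, and $\|\psi\|_w\le C$.

By Lemma \ref{l:first}, $G'\in\mathcal Y$ and $\mathcal K_1G'=G'$. Thus $G'=\ell(G')\psi+o(\|G'\|_w)$. It follows that $\|G'\|_w\asymp|\ell(G')|$ and $\ell(\psi)\to1$. Also $\ell(G')=-e^{-\gamma R}G(0)-\gamma\ell(G)$, and $\ell(G)\asymp1/(\gamma T)$ by Lemma \ref{l:inner} and \eqref{env}.

The resolvent of $P$ is therefore uniformly bounded on the circle of radius $\frac12$ about $1$. The Riesz projection $\Pi_\mu$ of $\mathcal K_\mu$ for this circle is holomorphic and equals $P+o(1)$, so it has rank one \cite{Kato}. We take $h_\mu=\Pi_\mu G'$.
\end{proof}

\subsection{Proof of Theorem \ref{t:eig}}
The eigenfunction satisfies $\mu h_\mu+(xh_\mu)'+\nu h_\mu=\kappa^{-1}\B h_\mu$. We test this equation with $\phi_\mu$. Since $x\phi_\mu'=\mu\phi_\mu$, the first two terms cancel, and
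\begin{equation}\label{disp}
(\kappa(\mu)-1)\int\nu h_\mu\phi_\mu=D(\zeta):=\iint|x-y|^\gamma\Delta\phi_\mu(x,y)h_\mu(x)G(y)\dd x\dd y .
\end{equation}
By Lemma \ref{l:loc},
\[
\int\nu h_\mu\phi_\mu=2R^\mu d^\gamma\ell(G)\ell(G')+o(\gamma/T).
\]
This has modulus of order $\gamma/T$, so it does not vanish. Hence $\kappa(\mu)=1$ whenever $D(\zeta)=0$.

We claim that, uniformly on $\mathcal O_A$,
\begin{equation}\label{dphi}
\Delta\phi_\mu(x,y)=\mu R^{\mu-1}(e^{-\zeta}-1)(x+y)+o(1/\gamma).
\end{equation}
First, $\phi_\mu(x)+\phi_\mu(y)=\mu R^{\mu-1}(x+y)+o(1/\gamma)$. If $\alpha>0$, then in the same way $\phi_\mu(x')+\phi_\mu(y')=\mu(\alpha R)^{\mu-1}(x+y)+o(1/\gamma)$, and $\alpha^{\mu-1}=e^{-\zeta}$. If $\alpha=0$, then $\mu\to1$ and $x+y=(u-v)/\gamma$, so
\[
\phi_\mu(x')+\phi_\mu(y')=(x+y)\,e^{-\zeta}\Big|\frac{u-v}2\Big|^{\zeta/T}=(x+y)e^{-\zeta}+o(1/\gamma).
\]
This proves \eqref{dphi}.

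Moreover $\gamma|\Delta\phi_\mu|+\gamma|x+y|\le C\Lambda$ for all $x>0$ and $y\in\R$. When $y<0$ and $|u|+|v|\le c\gamma$, this follows from the mean value theorem and, for $\alpha=0$, from the formula above. Otherwise it follows from $|\phi_\mu(x)|\le1+x^2$.

The integrand in \eqref{disp} is invariant under $(x,y)\mapsto(-x,-y)$. Lemma \ref{l:loc} and Proposition \ref{p:rank} therefore give
\[
D(\zeta)=\mu R^{\mu-1}(e^{-\zeta}-1)\iint|x-y|^\gamma(x+y)G'(x)G(y)\dd x\dd y+o(1/T).
\]
By symmetry in $x,y$ and an integration by parts in the direction $(1,1)$, the last integral equals $-2J$. Since $2JT\to1$,
\[
TD(\zeta)=\mu R^{\mu-1}(1-e^{-\zeta})+o(1).
\]
The factor $\mu R^{\mu-1}$ is bounded away from zero. By Rouch\'e's theorem, $D$ has a zero $\zeta=2\pi ik+o(1)$. For this value, $\LL h_\mu=\mu h_\mu$. The function $h_\mu$ is odd, so it has zero mass. Testing with $x$ gives $(\mu-1)\int xh_\mu=0$, so it has zero momentum.\qed

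\section{Non-convergence of generic solutions}\label{s:non}

We now fix $\gamma$ so large that the profile $G$ is unique and $\Re\mu_1>\frac12$.

\subsection{Solutions that stay near the profile}
Apply Lemma \ref{l:lin} with $m$ the self-similar solution, and pass to self-similar variables. This defines a strongly continuous semigroup $e^{s\LL}$ on $L^1_2$. It leaves invariant the subspace $X_0$ of functions with zero mass and momentum.

Let $f,\tilde f$ be solutions of \eqref{eq} with data $g,\tilde g\in\D$ close to $G$. Their difference solves the linear problem with source $\Q(f-\tilde f,f+\tilde f-2m)$. By \eqref{bil}, Lemma \ref{l:lin} and Proposition \ref{p:cauchy},
\begin{equation}\label{diff}
\|\Phi_1g-\Phi_1\tilde g-e^\LL(g-\tilde g)\|_2\le C\big(\|g-G\|_2+\|\tilde g-G\|_2\big)\|g-\tilde g\|_2 .
\end{equation}

\begin{lem}\label{l:cone}
There are $\delta>0$ and a nonempty open cone $\mathcal C\subset X_0$ with the following property. If $g,\tilde g\in\D$ and $g-\tilde g\in\mathcal C$, then for some integer $j\ge0$, one of $\Phi_jg$ and $\Phi_j\tilde g$ is at distance greater than $\delta$ from $G$ in $L^1_2$.
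\end{lem}

\begin{proof}
Let $\mathcal Ah=\B(\one_{|x|\le N}h)$. The map $x\mapsto\B\delta_x$ is continuous with values in $L^1_2$, so $\mathcal A$ is compact on $L^1_2$. Let $h(s)$ be a trajectory of the semigroup generated by $\LL-\mathcal A$, and let $\varpi=1+x^2/36$. Arguing as in \eqref{sign} for the part $|x|>N$,
\[
\frac{\mathrm d}{\mathrm ds}\int|h|\varpi\le\int|h|\Big[x\varpi'-\one_{|x|\le N}\nu\varpi+\one_{|x|>N}\big(C-c\langle x\rangle^{2+\gamma}\big)\Big]\le\frac14\int|h|\varpi
\]
if $N$ is large. Here we used $x\varpi'\le\frac14$ for $|x|\le2$, and $x\varpi'\le2\varpi\le\nu\varpi$ for $|x|\ge2$. By Duhamel's formula, $e^\LL-e^{\LL-\mathcal A}$ is compact. So the essential spectral radius of $e^\LL$ is at most $e^{1/4}$ (see \cite[Chapter IV]{EN}).

Choose $r\in(e^{1/4},e^{1/2})$ such that the circle of radius $r$ does not meet the spectrum. We obtain an invariant splitting $X_0=X_u\oplus X_c$, and $X_u\ne\{0\}$ by Theorem \ref{t:eig}. For some $\eta>0$ and an equivalent norm $|\cdot|$, we have $|e^\LL h|\ge(r+\eta)|h|$ on $X_u$ and $|e^\LL h|\le(r-\eta)|h|$ on $X_c$.

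Let $\mathcal C=\{h:|h_c|<|h_u|\}$, and take $\delta$ small. By \eqref{diff}, as long as both solutions are within $\delta$ of $G$, their difference stays in $\mathcal C$, and its component in $X_u$ grows by a factor at least $r>1$ at each step. This cannot continue forever.
\end{proof}

Let $\mathcal E$ denote either $\D$ or $\D\cap\mathcal S$, each with its own topology.

\begin{prop}\label{p:meagre}
For each integer $n\ge0$, the set
\[
\mathcal F_n=\{f_0\in\mathcal E:\ \|\Phi_jf_0-G\|_2\le\delta\text{ for all integers }j\ge n\}
\]
is closed and has empty interior.
\end{prop}

\begin{proof}
It is closed by Proposition \ref{p:cauchy}. Let $\mathcal U\subset\mathcal E$ be open and nonempty. For every large $M$, it contains a smooth $f_0$ that is positive on $(-M,M)$ and zero elsewhere. Since $\mathcal C$ is open, we may choose $M$ so that $\mathcal C$ contains a function supported in $[-Me^n,Me^n]$.

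On $L^1(-M,M)$, equation \eqref{eq} is a differential equation with a smooth vector field. The derivative of its flow is thus an isomorphism, and it preserves mass and momentum. Hence $D\Phi_n(f_0)$ maps $X_0\cap L^1(-M,M)$ onto $X_0\cap L^1(-Me^n,Me^n)$. By density, there is $\chi\in X_0\cap C_c^\infty(-M,M)$ with $D\Phi_n(f_0)\chi\in\mathcal C$.

For small $\varepsilon>0$ we then have $f_0+\varepsilon\chi\in\mathcal U$ and $\Phi_n(f_0+\varepsilon\chi)-\Phi_nf_0\in\mathcal C$. By Lemma \ref{l:cone}, these two data cannot both lie in $\mathcal F_n$.
\end{proof}

\subsection{Weak convergence implies strong convergence}
For the Maxwell model, results of this type are proved in \cite{FPTT} by Fourier methods. We use a comparison argument instead.

\begin{prop}\label{p:weak}
Let $f_0\in\D$ be positive almost everywhere. If $g(s)=\Phi_sf_0$ has a weak limit as $s\to\infty$, then $\|g(s)-G\|_2\to0$.
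\end{prop}

\begin{proof}
\emph{Step 1: the limit is $G$.} By \eqref{mom}, all moments converge, and the limit solves \eqref{steady}. Let $M_p=\int|x|^pg$. For $\varphi=|x|$ we have $\Delta\varphi\ge-2\min(|x|,|y|)$, so
\[
M_1'\ge M_1(1-2^{\gamma+1}M_\gamma).
\]
If the limit were $\delta_0$, then $M_1$ would grow exponentially, which is impossible. By (B), the limit is a profile, so it is $G$. In particular $\nu_{g(s)}\to\nu$ locally uniformly. Likewise $\Q^+(\rho,g(s))\to\Q^+(\rho,G)$ locally uniformly for each $\rho\in C_c(\R)$.

\emph{Step 2: a compactly supported subsolution.} Let $\omega=e^{-|x|}$ and $\mathcal N\rho=\RR_0\Q^+(\rho,G)$. The operator $\mathcal N$ is positive and $\mathcal NG=G$. One of $z+ar$ and $z-br$ has modulus at least $|z|+a|r|$, and $G\le C\omega$. So $\Q^+(\omega,G)\le C\omega$. By \eqref{res} and $\nu\ge|x|^\gamma$, we have $\RR_0\omega=o(\omega)$ at infinity. As $G$ is continuous and positive, $\mathcal N\omega\le\frac12\omega+C_0G$ for some $C_0$.

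For $0<\eta\le1/(4C_0)$, let $\rho=(G-\eta\omega)_+\in C_c(\R)$. Then, on the support of $\rho$,
\begin{equation}\label{sub}
\mathcal N\rho\ge G-\eta\mathcal N\omega\ge(1-C_0\eta)\rho+\tfrac14\eta\omega .
\end{equation}

\emph{Step 3: improvement of a lower bound.} For $0<\sigma_1<\sigma_2\le s$, Duhamel's formula gives
\[
g(s,x)\ge\int_{\sigma_1}^{\sigma_2}e^{-\sigma}\Q^+(g,g)(s-\sigma,e^{-\sigma}x)\exp\Big(-\int_0^\sigma\nu_g(s-\tau,e^{-\tau}x)\dd\tau\Big)\dd\sigma .
\]
If $g\ge\varepsilon\rho$ with $0<\varepsilon\le1$, then, using $\rho\le G$,
\[
\Q^+(g,g)\ge2\varepsilon\Q^+(\rho,g)-\varepsilon^2\Q^+(\rho,\rho)\ge\varepsilon(2-\varepsilon)\big[\Q^+(\rho,G)+o(1)\big].
\]
The error tends to zero as $s\to\infty$, locally uniformly in $x$ and uniformly in $\varepsilon$. Compare with \eqref{res} for $t=e^{-\sigma}$. Take $\sigma_1$ small, $\sigma_2$ large, and then $s_0$ large, so that all errors are absorbed by the term $\frac14\eta\omega$ in \eqref{sub}. For $s\ge s_0$ and all $\varepsilon\in(0,1]$ we obtain
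\begin{equation}\label{step}
g\ge\varepsilon\rho\ \text{ on }[s-\sigma_2,s-\sigma_1]\quad\Longrightarrow\quad g(s)\ge\Psi(\varepsilon)\rho,\qquad\Psi(\varepsilon)=(1-C_0\eta)\varepsilon(2-\varepsilon).
\end{equation}
The map $\Psi$ is increasing on $[0,1]$, and $\Psi(\varepsilon)>\varepsilon$ for $0<\varepsilon<\varepsilon_*:=2-(1-C_0\eta)^{-1}$.

\emph{Step 4: conclusion.} Let $\underline f=\min(f_0,1)\one_{[-1,1]}$. Then $f(t)\ge c\underline f$ for $0\le t\le1$. The function $\Q^+(\underline f,\underline f)$ is continuous and positive at $0$. So there is a fixed neighborhood of $0$ on which $f(t)$ is bounded below, locally uniformly in $t\ge1$. In self-similar variables this neighborhood eventually contains the support of $\rho$.

Hence $g\ge\varepsilon\rho$ on $[s_1,s_1+\sigma_2]$ for some $s_1\ge s_0$ and some $\varepsilon\in(0,\varepsilon_*)$. By \eqref{step}, this bound persists for all later times. It then improves to $g(s)\ge\Psi^j(\varepsilon)\rho$ for $s\ge s_1+j\sigma_2$, where $\Psi^j$ is the $j$-th iterate. Since $\Psi^j(\varepsilon)\to\varepsilon_*$,
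\[
\limsup_{s\to\infty}\|g(s)-G\|_0=2\limsup_{s\to\infty}\int(G-g(s))_+\le2\Big(1-\varepsilon_*\int\rho\Big).
\]
The right side tends to $0$ with $\eta$. The moment bounds then give convergence in $L^1_2$.
\end{proof}

\subsection{Proof of Theorem \ref{t:non}}
For each $n$, the set of $f_0\in\mathcal E$ with $|\{f_0>0\}\cap[-n,n]|>2n-1/n$ is dense, and it is open by Fatou's lemma. So the data that are positive almost everywhere form a residual set. By Proposition \ref{p:meagre}, it remains residual after we remove $\bigcup_n\mathcal F_n$.

Let $f_0$ belong to this set. Assertion (1) holds by the definition of $\mathcal F_n$, and (2) follows from Proposition \ref{p:weak}. If (3) failed, all integer moments of $g(s)$ would converge. By \eqref{mom}, their limits would satisfy Carleman's condition. Then $g(s)$ would converge weakly, contrary to (2).\qed

\section{Conclusion and perspectives}\label{s:end}

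For every restitution coefficient and all large $\gamma$, equation \eqref{eq} has a unique homogeneous cooling state, and generic solutions do not approach it. So no proof of convergence can cover all $\gamma>0$. We close with two open questions.

\subsection{Intermediate exponents}
Uniqueness is now known for small $\gamma$ \cite{ABCLT} and for large $\gamma$. It remains open in between, and so does convergence for hard rods. Our results do not contradict the simulations of \cite{ABCL}, which use $\gamma\le3$ and even initial data. The modes of Theorem \ref{t:eig} are odd, so a computation that preserves symmetry cannot see them. It would be useful to locate the threshold of instability, and to decide whether even solutions always converge.

\subsection{The attractor}
We have not described what the non-convergent solutions do. The number of unstable eigenvalues grows with $\gamma$, which suggests a sequence of Hopf bifurcations. These would give solutions of \eqref{eq} that are periodic in $\log t$ after rescaling. Their existence, and the possibility of chaotic cooling, remain to be studied.

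\end{document}
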